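\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hhat}{\widehat{H}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Reel}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Id}{Id}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}

\title{Loop Equations Under Exponential Tilts and Large Deviations at All Mesoscopic Scales for Wigner and Sample Covariance Matrices}
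\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Consider a real Wigner or sample covariance matrix of size $n$ with sub-Gaussian entries, for instance random signs, and a spectral window that typically contains of the order of $k$ eigenvalues, in the bulk or at the right edge. For every $k$ with $1\ll k\ll n$, we prove a full large deviation principle at speed $k^2$ for the rescaled spectral measure. The rate function is an explicit logarithmic energy, the same for all laws of the entries. This universality fails when $k$ is of order $n$. We deduce that a gap of $k$ mean spacings in the bulk has probability $\exp(-(\pi^2/16+o(1))k^2)$ for $1\ll k\le n/\log^2n$, and that the largest eigenvalue satisfies a left tail bound with the Tracy--Widom constant $1/24$ in the whole moderate deviation range. The main tool is a loop equation which remains valid when the law of the matrix is tilted by a weight of size $e^{k^2}$.
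\end{abstract}

\textbf{AMS 2020 Subject Classification.} 60B20, 60F10, 15B52.

\medskip
\textbf{Key words.} Random matrices; Large deviations; Mesoscopic scales; Universality; Loop equation; Gap probability.

\tableofcontents

\section{Introduction}

In what follows, $\HH$ is the open upper half-plane and $C_c^\infty$ is the space of smooth real functions on $\R$ with compact support. For a matrix $A$, we write $A^t$, $\|A\|$ and $\|A\|_2$ for its transpose, its operator norm and its Hilbert--Schmidt norm. We set $x\wedge y=\min(x,y)$, $x_\pm=\max(\pm x,0)$ and $f[x,y]=\frac{f(x)-f(y)}{x-y}$, with $f[x,x]=f'(x)$. A real random variable $Z$ is called \emph{sub-Gaussian} if $\E e^{aZ^2}<\infty$ for some $a>0$. (In \cite{Groux}, the same word refers to heavier tails.)

\subsection{Large deviations for spectral measures}

Let $\mu_A=\frac1n\sum_j\delta_{\lambda_j(A)}$ be the empirical spectral measure of a symmetric $n\times n$ matrix $A$. For a Wigner matrix, it converges to the semicircular law, with density $\frac1{2\pi}\sqrt{4-x^2}$ on $(-2,2)$. For a sample covariance matrix with ratio $c$, it converges to the Marchenko--Pastur law, whose density on $(a_c,b_c)=((1-\sqrt c)^2,(1+\sqrt c)^2)$ is $\sqrt{(b_c-x)(x-a_c)}/(2\pi cx)$. The purpose of large deviation theory is to find the probability of seeing another profile. Random elements $Z_n$ satisfy the \emph{large deviation principle} (LDP) with speed $v_n$ and good rate function $I$ if $I\ge0$ has compact level sets and, for $O$ open and $F$ closed,
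\[
\liminf_{n\to\infty}\frac1{v_n}\log\PR(Z_n\in O)\ge-\inf_OI\,,\qquad
\limsup_{n\to\infty}\frac1{v_n}\log\PR(Z_n\in F)\le-\inf_FI\,.
\]

For Gaussian entries, the LDP for $\mu_A$ is due to Ben Arous and Guionnet \cite{BAG} and to Hiai and Petz \cite{HP}. The speed is $n^2$, and the rate function is a logarithmic energy which is read off from the joint density of the eigenvalues. Without such a density, LDPs were obtained by Bordenave and Caputo \cite{BC} for Wigner matrices and by Groux \cite{Groux} for sample covariance matrices, when the entries have tails $e^{-at^\alpha}$ with $\alpha<2$. There the speed is $n^{1+\alpha/2}$, and deviations are caused by a few very large entries. Sparse and heavy-tailed models are treated in \cite{Augeri,BGM}. In all these non-Gaussian results, the repulsion between eigenvalues is absent from the rate function. For sub-Gaussian entries, the upper tail of the largest eigenvalue is understood at speed $n$ \cite{GH,CDG}, but the LDP for the spectral measure is a long-standing problem, see \cite{Guionnet}.

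The same question can be asked in a window containing about $k$ eigenvalues. For fixed $k$, the eigenvalues converge to the sine or the Airy process. The large deviations of these limit processes are well studied. Dyson \cite{Dyson} predicted the probability of a large gap in the bulk, see \cite{VV} for a proof for all $\beta$. Holcomb and Valk\'o \cite{HV} proved an LDP for the number of points in a long interval. Zhong \cite{Zhong} proved the LDP for the rescaled Airy process which had been predicted in \cite{CGKLT}. In these works the size of the matrix is sent to infinity first.

For non-Gaussian matrices and $1\ll k\ll n$, the typical fluctuations are known to be universal \cite{HK}. Comparison with Gaussian matrices also reaches events of polynomially small probability. For example, under moment assumptions, Erd\H{o}s and Xu \cite{EX} showed that $\PR(\lambda_{\max}\le2-xn^{-2/3})\le Ce^{-x^3/C}$ for $1\le x=O((\log n)^{1/3})$. A change of the density in the window, however, has probability $e^{-\Theta(k^2)}$.

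We prove here that the LDP holds at every scale $1\ll k\ll n$, for all sub-Gaussian entries, and that it is governed by the logarithmic energy.

\subsection{Mesoscopic windows}\label{windows}

We consider two models. In both, the laws of the entries are centred, sub-Gaussian and independent of $n$. They need not be symmetric or have a density.
\begin{itemize}
\item[(W)] $M=X/\sqrt n$, where $X$ is a real symmetric $n\times n$ matrix with independent entries on and above the diagonal. The entries above the diagonal are i.i.d.\ with variance 1, and the diagonal entries are i.i.d.
\item[(C)] $M=XX^t/p$, where $X$ is a real $n\times p$ matrix with i.i.d.\ entries of variance 1, and $c_n=n/p\to c\in(0,\infty)$.
\end{itemize}
Let $\rho$ be the limiting spectral density, and let $k=k_n$ be any sequence of integers such that
\[
k\to\infty\qquad\text{and}\qquad k/n\to0\,.
\]

\begin{Definition}\label{def_window}
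A \emph{bulk window} has a centre $E_n$ converging to a point of $(-2,2)$ in case (W), or of $(a_c,b_c)$ in case (C), and a width $\ell_n\sim k/(n\rho(E_n))$. An \emph{edge window} is given by $E_n=2$, $\ell_n\sim(k/n)^{2/3}$ in case (W), and by $E_n=b_{c_n}$, $\ell_n\sim\sqrt c\,(b_ck/n)^{2/3}$ in case (C). The \emph{local spectral measure} is
\[
\xi_n=\frac1k\sum_{j=1}^n\delta_{(\lambda_j(M)-E_n)/\ell_n}\,.
\]
\end{Definition}

We view $\xi_n$ as an element of the space of positive Radon measures on $\R$, with the vague topology. Its typical value $\xi_0$ and three related functions are
\[
\begin{array}{lllll}
\text{bulk:}&\xi_0=dx\,,&s_0(z)=\ii\pi\,,&q(z)=-\pi^2\,,&\zeta(x)=0\,,\\[1mm]
\text{edge:}&\xi_0=\frac1\pi\sqrt{x_-}\,dx\,,&s_0(z)=\sqrt z\,,&q(z)=z\,,&\zeta(x)=\frac23x_+^{3/2}\,.
\end{array}
\]

To treat the two models together, we use a symmetric $N\times N$ matrix $H$ which is linear in $X$. In case (W), let
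\[
N=n\,,\quad H=M\,,\quad E=E_n\,,\quad\ell=\ell_n\,,\quad\kappa=\tfrac12\,,\quad D(w)=\tfrac{w^2}4-1\,.
\]
In case (C), let $N=n+p$, $d=(p-n)/N$, $\kappa=1$ and
\[
H=\frac1{\sqrt N}\begin{pmatrix}0&X\\X^t&0\end{pmatrix},\quad E=\sqrt{\frac{pE_n}N}\,,\quad\ell=\frac{E\ell_n}{2E_n}\,,\quad D(w)=w^2-2+\frac{d^2}{w^2}\,.
\]
In the latter case, the non-zero eigenvalues of $H$ are the $\pm\sqrt{p\lambda/N}$, where $\lambda$ is a non-zero eigenvalue of $M$. The function $\frac1\pi\sqrt{D_-}$ is the semicircular density, or the Marchenko--Pastur density written for $H$. So Definition \ref{def_window} and a Taylor expansion give
\begin{equation}\label{q_limit}
(N\ell/k)^2\,D(E+\ell z)\longrightarrow q(z)\,.
\end{equation}
With $R(w)=(H-w)^{-1}$, we define the \emph{local Stieltjes transform}
\begin{equation}\label{def_sn}
s_n(z)=\frac{N\ell}k\left(\frac1N\Tr R(w)+\kappa w\right),\qquad w=E+\ell z\,.
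\end{equation}
It belongs to the space $\NN$ of analytic functions on $\HH$ with non-negative imaginary part, endowed with locally uniform convergence. To each $s\in\NN$ corresponds the measure $\xi_s=\lim_{y\downarrow0}\frac1\pi\Imag s(x+\ii y)\,dx$, see Appendix \ref{nevanlinna}. Here $\xi_{s_n}=\frac1k\sum_j\delta_{(\lambda_j(H)-E)/\ell}$. This is $\xi_n$ in case (W), and differs from it by a negligible change of coordinate in case (C).

Let $\TT$ be the real vector space spanned by $C_c^\infty$ and by the real and imaginary parts of the functions $x\mapsto(x-z)^{-1}$, $z\in\HH$. An element $s\in\NN$ acts linearly on $\TT$ by $\langle s,f\rangle=\int f\,d\xi_s$ for $f\in C_c^\infty$ and $\langle s,(\cdot-z)^{-1}\rangle=s(z)$. For every $f\in\TT$, the difference $\langle s_n,f\rangle-\int f\,d\xi_{s_n}$ is deterministic.

\begin{Definition}
A \emph{tilt} is a function $\Phi(s)=\varphi(\langle s,f_1\rangle,\dots,\langle s,f_r\rangle)$ on $\NN$, where $f_1,\dots,f_r\in\TT$ and $\varphi\in C^2(\R^r)$ has bounded first and second derivatives. Its gradient at $s$ is $\nabla\Phi(s)=\sum_a(\partial_a\varphi)f_a\in\TT$. The associated tilted law is
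\[
d\Q=\frac{e^{k^2\Phi(s_n)}}{\E\,e^{k^2\Phi(s_n)}}\,d\PR\,.
\]
\end{Definition}

\subsection{Main results}

The three theorems below hold for both models (W) and (C). The first one says that the loop equation of Gaussian matrices survives the tilt.

\begin{Theorem}\label{thm_loop}
Consider a bulk or edge window and a tilt $\Phi$. Then $\limsup_n\E_\Q|s_n(\ii)|^2$ is bounded by a constant depending only on $\Phi$, so the laws of $s_n$ under $\Q$ are tight. Each of their limit points is carried by functions $s$ such that, with $f=\nabla\Phi(s)$,
\begin{equation}\label{loop}
s(z)^2-q(z)=2\int\frac{f'(x)}{x-z}\,d\xi_s(x)\qquad\text{for all }z\in\HH\,.
\end{equation}
\end{Theorem}

From this we will derive our principal result. Set
\[
\sigma(f,g)=\frac1{2\pi^2}\iint f[x,y]\,g[x,y]\,dx\,dy\,,\qquad\sigma^2(f)=\sigma(f,f)\,.
\]

\begin{Theorem}\label{thm_LDP}
In any bulk or edge window with $1\ll k\ll n$, the measure $\xi_n$ satisfies the LDP in the vague topology, with speed $k^2$ and good rate function
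\begin{equation}\label{rate}
I(\xi)=\sup_{f\in C_c^\infty}\left\{\int f\,d(\xi-\xi_0)-\frac12\sigma^2(f)\right\}+\int\zeta\,d\xi\,.
\end{equation}
\end{Theorem}

When $\xi-\xi_0$ has a bounded density, compact support and total mass zero, Plancherel's formula turns (\ref{rate}) into
\[
I(\xi)=-\frac12\iint\log|x-y|\,d(\xi-\xi_0)(x)\,d(\xi-\xi_0)(y)+\int\zeta\,d\xi\,.
\]
This is the local form of the energy of \cite{BAG,HP}. At the edge, it is the energy found in \cite{CGKLT,Zhong} for the Airy process with $\beta=1$.

The condition $k=o(n)$ is necessary for universality. Indeed, a matrix of random signs has rank one with probability at least $e^{-Cn^2}$, whereas the Gaussian rate functions are infinite at $\delta_0$. The case where $k$ is proportional to $n$ is not solved here. Table \ref{table} summarizes the situation.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
Entries&Scale&Speed&Rate function\\\hline
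Gaussian \cite{BAG,HP}&$k=n$&$n^2$&logarithmic energy\\
Tails $e^{-at^\alpha}$, $\alpha<2$ \cite{BC,Groux}&$k=n$&$n^{1+\alpha/2}$&cost of large entries\\
Sub-Gaussian (Theorem \ref{thm_LDP})&$1\ll k\ll n$&$k^2$&logarithmic energy\\\hline
\end{tabular}
\caption{Full LDPs for the spectral measure in a window of about $k$ eigenvalues.}\label{table}
\end{table}

Our last result concerns the probability of an empty region.

\begin{Theorem}\label{thm_gap}
\begin{itemize}
\item[(i)] In a bulk window with $1\ll k\le n/\log^2n$,
\[
\lim_{n\to\infty}\frac1{k^2}\log\PR\left(M\text{ has no eigenvalue in }\left(E_n-\tfrac{\ell_n}2,E_n+\tfrac{\ell_n}2\right)\right)=-\frac{\pi^2}{16}\,.
\]
The upper bound holds for all $1\ll k\ll n$.
\item[(ii)] In an edge window with $1\ll k\ll n$,
\[
\limsup_{n\to\infty}\frac1{k^2}\log\PR\left(\lambda_{\max}(M)\le E_n-\ell_n\right)\le-\frac1{24}\,.
\]
\end{itemize}
\end{Theorem}

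Part (i) is the leading term of Dyson's formula. For Wigner matrices, part (ii) reads
\[
\PR\left(\lambda_{\max}\le2-xn^{-2/3}\right)\le e^{-(1-o(1))x^3/24}\qquad\text{for }1\ll x\ll n^{2/3}\,.
\]
The constant is that of the left tail of the Tracy--Widom law. We do not prove the matching lower bound at the edge.

Our proofs borrow from several sources. The use of loop equations under a tilted measure goes back to Johansson \cite{Johansson}, and their interpretation as changes of variables is exploited in \cite{Shcherbina,BLS}. These works concern ensembles with an explicit eigenvalue density. For independent entries, approximate integration by parts was developed in \cite{KKP} and is used in \cite{BC,Groux,HK}. Recently, Bourgade and Huang \cite{BH} showed that loop equations characterize the microscopic statistics. Two points are specific to the present problem. First, the tilt may change the law of some entries substantially, and we must show that these entries contribute little. Second, equation (\ref{loop}) alone does not fix the masses of the components of the support of $\xi_s$. We overcome this by using (\ref{loop}) for non-linear tilts, which yields a change of variables formula for the unknown rate function.

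\medskip
Theorem \ref{thm_loop} is proved in Section \ref{section_loop}, Theorem \ref{thm_LDP} in Section \ref{section_LDP} and Theorem \ref{thm_gap} in Section \ref{section_gap}. Appendix \ref{appendix_concentration} contains the concentration estimates, and Appendix \ref{appendix_tools} some elementary tools.

\section{The loop equation}\label{section_loop}

We now turn to Theorem \ref{thm_loop}. Let $\LL_\Phi(s,z)$ be the left-hand side of (\ref{loop}) minus its right-hand side. It is a continuous function of $s$. We use the notations
\[
\Hhat=\frac{H-E}\ell\,,\qquad\chi=(1+\Hhat^2)^{-1}=\ell\Imag R(E+\ii\ell)\,,\qquad Y=\frac1k\Tr\chi\le|s_n(\ii)|\,.
\]
In this section, the function $\varphi$ defining the tilt may depend on $n$, provided that the bounds on its derivatives do not. The $f_a$ are fixed, and we may assume $\varphi(0)=0$. The theorem will follow from an estimate in expectation.

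\begin{Proposition}\label{prop_loop}
For each $z\in\HH$, we have $|\E_\Q\LL_\Phi(s_n,z)|\le o(1)\,(1+\E_\Q Y)$.
\end{Proposition}

From now on $n$ is large, and $C$ is a constant independent of $n$ whose value may change. Put
\[
\eps=k/N\,,\qquad\delta=\eps/\ell\,,\qquad\Gamma=\log(1/\eps)\,.
\]
In both types of window,
\begin{equation}\label{scales}
\eps/C\le\ell\le C\eps^{2/3}\,,\qquad\eps^{1/3}/C\le\delta\le C\,,\qquad k+\log N\le Ck\Gamma\,.
\end{equation}
We write $a\lesssim b$ for $a\le C\Gamma^Cb$.

Three simple facts will be used repeatedly. First, suppose that one row of $H$ and the corresponding column are modified. The eigenvalue counting function changes by at most 2, and $f_a'$ is integrable, so $k^2\Phi(s_n)$ changes by at most $Ck$. Hence, if $\mathcal F$ is generated by the entries outside a given row and column, or by all entries but one, then for every $Z\ge0$,
\begin{equation}\label{one_row}
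\E_\Q(Z\,|\,\mathcal F)\le e^{Ck}\,\E(Z\,|\,\mathcal F)\,.
\end{equation}

Second, let $\Lambda=\max_{i,j}|R_{ij}(E+\ii\ell)|$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{entries}
|F(\Hhat)_{ij}|\le\sqrt{\chi_{ii}\chi_{jj}}\le\ell\Lambda\qquad\text{if }|F(x)|\le(1+x^2)^{-1}\,.
\end{equation}
Applied to a multiple of $(x-z)^{-1}-(x-\ii)^{-1}$, this gives, for non-real $z$ in a bounded set,
\begin{equation}\label{entries_z}
|R_{ij}(E+\ell z)|\le C\Lambda/|\Imag z|\,.
\end{equation}

Third, in case (C) the indices form two \emph{blocks}, $\{1,\dots,n\}$ and $\{n+1,\dots,N\}$. Let $\tau_1,\tau_2$ be the sums of $R_{ii}(w)/N$ over these blocks. As $XX^t$ and $X^tX$ have the same non-zero eigenvalues,
\begin{equation}\label{blocks}
\tau_1-\tau_2=d/w\,.
\end{equation}
Note that $E$ stays away from 0 in this case. In case (W) there is a single block.

\subsection{Proof of Theorem \ref{thm_loop}}

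\begin{proof}[Proof, assuming Proposition \ref{prop_loop}]
Let $\Theta$ be a tilt with values in $[1,3]$. The law associated with $\Phi+k^{-2}\log\Theta$ is $\Theta\,d\Q/\E_\Q\Theta$, and this change of tilt modifies $\LL_\Phi(s_n,z)$ by at most $CY/k^2$. Proposition \ref{prop_loop} therefore gives
\begin{equation}\label{weighted}
|\E_\Q[\Theta(s_n)\LL_\Phi(s_n,z)]|\le o(1)\,(1+\E_\Q|s_n(\ii)|)\,.
\end{equation}
By linearity, this holds whenever the real and imaginary parts of $\Theta$ are bounded tilts.

Take $z=\ii$ and $\Theta(s)=\overline{s(\ii)}^2/(1+|s(\ii)|^2)$. Since $|\LL_\Phi(s,\ii)-s(\ii)^2|\le C_\Phi(1+|s(\ii)|)$, we get
\[
\E_\Q|s_n(\ii)|^2-1\le(C_\Phi+o(1))\,(1+\E_\Q|s_n(\ii)|)\,.
\]
As $s_n(\ii)$ is bounded for each $n$, the moment bound follows. It implies tightness, because the sets $\{|s(\ii)|\le L\}$ are compact.

Now let $\Q_\infty$ be a limit point, and let $\Theta$ be a smooth compactly supported function of $(s(\ii),s(z_1),\dots,s(z_r))$. Then $\Theta\LL_\Phi(\cdot,z)$ is bounded and continuous, so its $\Q_\infty$-integral vanishes by (\ref{weighted}). Such functions $\Theta$ determine finite complex measures on $\NN$. Thus $\LL_\Phi(\cdot,z)=0$ almost surely, and it remains to let $z$ run through a countable dense set.
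\end{proof}

\subsection{A bound on the resolvent}

Thanks to (\ref{one_row}), the induction on scales used for local laws (see \cite{ESY}) can be run directly under $\Q$.

\begin{Lemma}\label{lemma_resolvent}
There is a constant $K$ such that the following holds with $\Q$-probability at least $1-N^{-20}$: we have $\Lambda\le K\Gamma$, and $\max_i|R_{ii}(E+\ii\eta)|\le K$ for all dyadic $\eta=2^{-r}\in[K\Gamma\ell,1]$.
\end{Lemma}

\begin{proof}
Let $\vartheta$ be a small constant and $L$ a large one. Fix a dyadic $\eta_0\in[L\Gamma\ell,2L\Gamma\ell]$, and let $w=E+\ii\eta$ with $\eta\in[\eta_0,1]$ dyadic. The Schur complement formula reads
\[
1/R_{ii}=H_{ii}-w-h_i^tR^{(i)}h_i\,,
\]
where $R^{(i)}$ is the resolvent of the minor without the index $i$, and $h_i$ is the rest of the $i$-th column. Let $y_i=\frac1N\Imag\Tr R^{(i)}$, so that $\|R^{(i)}\|\le1/\eta$ and $\|R^{(i)}\|_2^2=Ny_i/\eta$. Under $\PR$ and given the minor, inequality (\ref{HW}) shows that $h_i^tR^{(i)}h_i$ is within $\vartheta(1+y_i)$ of its mean, and that $|H_{ii}|\le\vartheta$, except with probability $C\exp(-\vartheta^2N\eta/C)$. By (\ref{scales}) and (\ref{one_row}), if $L$ is large given $\vartheta$, these bounds hold for all $i$ and $\eta$ with $\Q$-probability at least $1-N^{-20}$. We work on this event.

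Let $t_i^*$ be the sum of $R_{jj}/N$ over the block of $i$. Let $t_i$ be the sum over the other block in case (C), and $t_i=t_i^*$ in case (W). From $R_{jj}-R^{(i)}_{jj}=R_{ij}^2/R_{ii}$ and $\sum_j|R_{ij}|^2\le|R_{ii}|/\eta$, we see that removing the index $i$ changes these sums by at most $1/(N\eta)\le\vartheta$. Therefore
\begin{equation}\label{schur}
|1/R_{ii}+w+t_i|\le4\vartheta\left(1+\max_j|R_{jj}|\right).
\end{equation}

We show by induction that $\max_i|R_{ii}|\le K_0$ at all these scales, for a suitable $K_0\ge1$. This is clear for $\eta=1$. Suppose that it holds at $2\eta$. Since $|\partial_\eta R_{ii}|\le|R_{ii}|/\eta$, we have $\max_i|R_{ii}|\le2K_0$ at $\eta$. If $\vartheta$ is small given $K_0$, then (\ref{schur}) yields
\[
|1+(w+t_i)R_{ii}|\le1/2\qquad\text{for all }i\,.
\]
Summing over a block gives $|w+t_i|\,|t_i^*|\ge1/C$, while $|t_i^*|\le|w+t_i|+C$ by (\ref{blocks}). So $|w+t_i|\ge1/C_0$, where $C_0\ge1$ does not depend on $K_0$. Hence $|R_{ii}|\le3C_0/2$, and the induction closes with $K_0=3C_0/2$.

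Finally, for all real $x$,
\[
\frac1{|x-\ii\ell|}\le1+C\,\frac{\eta_0}\ell\,\frac{\eta_0}{x^2+\eta_0^2}+C\sum_\eta\frac\eta{x^2+\eta^2}\,,
\]
where the sum is over the at most $C\Gamma$ dyadic scales in $[\eta_0,1]$. The diagonal entries of $|R(E+\ii\ell)|$ are thus at most $C\Gamma$, and $\Lambda\le C\Gamma$ by the Cauchy--Schwarz inequality.
\end{proof}

We enlarge $K$ so that the lemma also holds for $\Phi=0$, that is, under $\PR$.

\subsection{Delocalization}

The derivative of $k^2\Phi(s_n)$ with respect to an entry of $X$ has the form $2\delta\sqrt NA_{ij}$, where $A$ is a function of $\Hhat$. The next lemma shows that the entries for which it is not small carry a negligible part of $\|A\|_2^2$.

\begin{Lemma}\label{lemma_deloc}
Let $\vartheta\in(0,1)$. With $\Q$-probability at least $1-2N^{-20}$, every matrix $A=F(\Hhat)$ with $F$ real and $|F(x)|\le(1+x^2)^{-1}$ satisfies
\[
\sum_{i,j}A_{ij}^2\left(1\wedge NA_{ij}^2\right)\le3\vartheta k(1+Y)\,.
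\]
\end{Lemma}

\begin{proof}
Let $\Omega=\{\Lambda\le K\Gamma\}$ and $r=\lceil K\Gamma\ell N/\vartheta\rceil$. Consider the vectors of the unit ball of $\R^N$ with at most $r$ non-zero coordinates. They admit a $\vartheta$-net $\mathcal V$ with
\[
\log|\mathcal V|\le r\log\frac{3eN}{r\vartheta}\le N\sqrt\eps\,.
\]
Let $\Omega'$ be the event that $\Tr(\Pi\chi)\le\vartheta^2k$ for every orthogonal projection $\Pi$ onto the span of $k$ vectors of $\mathcal V$. By Proposition \ref{prop_subspace} and a union bound, $\PR(\Omega'^c)\le\exp(-kN/(C\Gamma^4))$. On $\Omega$ we have $|s_n(\ii)|\le C\Gamma/\delta$, hence $|k^2\Phi(s_n)|\le CkN\Gamma\ell$. As $\PR(\Omega)\ge1/2$, it follows that
\[
\Q(\Omega\setminus\Omega')\le2\exp\left(CkN\Gamma\ell-\frac{kN}{C\Gamma^4}\right)\le N^{-20}\,.
\]

We now argue deterministically on $\Omega\cap\Omega'$. Let $B$ be obtained from $A$ by keeping the entries with $NA_{ij}^2>\vartheta$ and setting the others to 0. The others contribute at most $\vartheta\|A\|_2^2\le\vartheta kY$ to the sum, so it suffices to bound $\|B\|_2^2$.

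Let $(e_i)$ be the canonical basis. Since $|Ae_i|^2\le\chi_{ii}\le K\Gamma\ell$, each column of $B$ has at most $r$ non-zero entries. Choose $b_i\in\mathcal V$ within $\vartheta$ of $Be_i/\sqrt{\chi_{ii}}$, and set
\[
a_i=\frac{\chi^{-1/2}Ae_i}{\sqrt{\chi_{ii}}}\,,\qquad\pi_i=\frac{\chi_{ii}}{kY}\,,\qquad T=\sum_i\pi_ib_ia_i^t\,.
\]
Then $\pi$ is a probability vector, $|a_i|\le1$, and
\[
\|B\|_2^2=\sum_i\langle Ae_i,Be_i\rangle\le kY\left(\Tr(\chi^{1/2}T)+\vartheta\right).
\]
Moreover, $\sum_i\pi_ia_ia_i^t=A^2\chi^{-1}/(kY)$ has norm at most $1/(kY)$, so $\|T\|_2^2\le1/(kY)$.

As in Maurey's empirical method, draw $k$ independent indices with law $\pi$, and let $\widehat T$ be the average of the corresponding matrices $b_ia_i^t$. The mean of $\widehat T$ is $T$, and the mean of $\|\widehat T\|_2^2$ is at most $\frac1{kY}+\frac1k$. If $\Pi$ is the projection onto the span of the selected $b_i$, then
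\[
\Tr(\chi^{1/2}\widehat T)=\Tr(\chi^{1/2}\Pi\widehat T)\le\Tr(\Pi\chi)^{1/2}\|\widehat T\|_2\le\vartheta\sqrt k\,\|\widehat T\|_2\,.
\]
Averaging gives $\Tr(\chi^{1/2}T)\le\vartheta\sqrt{1+1/Y}$, hence $\|B\|_2^2\le2\vartheta k(1+Y)$.
\end{proof}

\subsection{Integration by parts}

\begin{proof}[Proof of Proposition \ref{prop_loop}]
Fix $z\in\HH$. Let $w=E+\ell z$, $R=R(w)$, $f=\nabla\Phi(s_n)$ and $A=f'(\Hhat)$. Note that $|f'(x)|\le C/(1+x^2)$. We set $\omega(g)=|g|\wedge g^2$ and
\begin{gather*}
g_{ij}=2\delta\sqrt NA_{ij}\,,\qquad\gamma_{ij}=|g_{ij}|+\eps\sqrt N|R_{ij}|\,,\\
G_{ij}=NH_{ij}R_{ij}+R_{ii}R_{jj}+R_{ij}^2-\sqrt Ng_{ij}R_{ij}\,.
\end{gather*}
Below, $(i,j)$ runs over all ordered pairs in case (W), and over pairs in different blocks in case (C). For a Gaussian off-diagonal entry, $\E_\Q G_{ij}$ would vanish. We estimate it in two steps, then sum the errors, and finally identify the sum of the $G_{ij}$.

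\medskip\noindent\fbox{\textbf{First step: Dependence on one entry.}}

\smallskip\noindent
Fix such a pair with $i\ne j$, and let $Z=\sqrt NH_{ij}$. With all other entries frozen, let $F(x)$ and $v(x)$ be the values of $R_{ij}$ and $k^2\Phi(s_n)$ when $Z$ is replaced by $x$. Differentiation gives $v'=g_{ij}$ and
\[
F'=-\frac{R_{ii}R_{jj}+R_{ij}^2}{\sqrt N}\,,\qquad F''=\frac{2R_{ij}(3R_{ii}R_{jj}+R_{ij}^2)}N\,,
\]
all evaluated at the modified matrix. Hence $G_{ij}=G(Z)$, where $G=\sqrt N(xF-F'-v'F)$.

Let $\Omega_{ij}$ be the event that $\Lambda\le2K\Gamma$ when $Z$ is replaced by 0, and let $\E'$ be the $\Q$-expectation given the other entries. Take $x_0=L\sqrt{k\Gamma}$ with $L$ a large constant. By (\ref{scales}) and (\ref{one_row}),
\[
\E'[(1+Z^2)\one_{|Z|>x_0}]\le N^{-20}\,.
\]
By the resolvent identity, changing $H_{ij}=H_{ji}$ by at most $1/(4\Lambda)$ at most doubles $\Lambda$. Since $x_0\Gamma/\sqrt N\to0$, Lemma \ref{lemma_resolvent} gives $\Q(\Omega_{ij}^c)\le2N^{-20}$. All the quantities considered are bounded by $CN^4(1+Z^2)$. So the events $\Omega_{ij}^c$ and $\{|Z|>x_0\}$ contribute $O(N^{-10})$, which is smaller than $\eps$, and we disregard them.

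On $\Omega_{ij}$, we have $\Lambda\le4K\Gamma$ for all $|x|\le x_1=\sqrt N/(8K\Gamma)$. On this range, the derivative of $\Tr f_a(\Hhat)$ in $x$ is $2f_a'(\Hhat)_{ij}/(\ell\sqrt N)$, which is $O(\Gamma/\sqrt N)$ by (\ref{entries}). By (\ref{HS}), we can write $\ell^{-1}f_a'(\Hhat)=\int R(E+\ell z')\,d\nu(z')$, where $|\Imag z'|^{-2}$ is $|\nu|$-integrable. So (\ref{entries_z}) shows that the second derivative is $O(\Gamma^2/N)$. It follows that $|v'|\le Ck\Gamma/\sqrt N$ and $|v''|\le C\eps\Gamma^2$ for $|x|\le x_1$. For $|x|>x_1$, we still have $|v(x)-v(0)|\le Ck$. With $g_0=v'(0)$, we obtain
\begin{equation}\label{v_quadratic}
|v(x)-v(0)-g_0x|\le C\eps\Gamma^2x^2\qquad\text{for all }x\in\R\,.
\end{equation}

Let $\gamma_0=|g_0|+\eps\sqrt N|F(0)|$. For $|x|\le x_0$, we have $|x|/\sqrt N\lesssim\sqrt\eps$, and the formulas above give
\begin{equation}\label{increments}
\sqrt N|F(x)-F(0)|\lesssim|x|\,,\qquad|v'(x)-g_0|\lesssim\eps|x|\,,
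\end{equation}
as well as
\[
\sqrt N|F'(x)-F'(0)|\lesssim\sqrt\eps\,(|F(0)|+\sqrt\eps)\lesssim1\wedge(\gamma_0+\eps)\,.
\]
Consequently,
\begin{multline}\label{G_expansion}
\left|G(x)-\sqrt NF(0)(x-g_0)-\sqrt NF'(0)(x^2-1)\right|\\
\lesssim(1+x^2)\left(1\wedge(\gamma_0+\eps)\right)+\gamma_0|x|\,.
\end{multline}

\medskip\noindent\fbox{\textbf{Second step: Conditional expectation.}}

\smallskip\noindent
The conditional law of $Z$ is its original law tilted by $e^v$. By (\ref{v_quadratic}), Lemma \ref{lemma_tilt} applies with $\tau=C\eps\Gamma^2$. Combining it with (\ref{G_expansion}) and $\sqrt N|F'(0)|\lesssim1$, we get on $\Omega_{ij}$
\begin{equation}\label{conditional}
|\E'G(Z)|\le C\eps^{-1}\gamma_0\,\omega(g_0)+C\Gamma^C(\eps+\gamma_0+\gamma_0^2)\,.
\end{equation}

Let us return to the actual matrix. Since $\E'Z^2\le C(1+\gamma_0^2)$, we have $|Z|\le x_0\wedge C(1+\gamma_0)$ with conditional probability at least $1/2$. On that event, (\ref{increments}) gives
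\[
|\gamma_{ij}-\gamma_0|+|g_{ij}-g_0|\lesssim\eps(1+\gamma_0)\,.
\]
The function $\omega$ is Lipschitz and $\omega(g_{ij})\le\gamma_{ij}$. So, on that event, we may replace $(\gamma_0,g_0)$ by $(\gamma_{ij},g_{ij})$ in the right-hand side of (\ref{conditional}), at the cost of larger constants. Taking expectations,
\begin{equation}\label{one_entry}
|\E_\Q G_{ij}|\le\E_\Q\left[C\eps^{-1}\gamma_{ij}\,\omega(g_{ij})+C\Gamma^C(\eps+\gamma_{ij}+\gamma_{ij}^2)\right].
\end{equation}

For a diagonal entry in case (W), a cruder bound is enough. Estimates (\ref{v_quadratic}) and (\ref{increments}) hold with the same proof, and $|g_0|\lesssim k/\sqrt N$. Lemma \ref{lemma_tilt} gives
\[
\sqrt N\,|\E'ZF(Z)|\lesssim\sqrt N(\eps+|g_0|)+1+g_0^2\lesssim k\,.
\]
The other terms of $G_{ii}$ are also $\lesssim k$, by (\ref{entries}). Thus the diagonal contributes $O(\eps\Gamma^C)$ to $N^{-2}\sum\E_\Q G_{ij}$.

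\medskip\noindent\fbox{\textbf{Third step: Sum of the errors.}}

\smallskip\noindent
We have $\|A\|_2^2\le CkY$ and $\|R\|_2^2\le CkY/\ell^2$, so that
\[
N^{-2}\sum\gamma_{ij}^2\le C\eps\delta^2Y\,.
\]
After summation and division by $N^2$, the last term of (\ref{one_entry}) is therefore $\lesssim(\eps+\delta\sqrt\eps)(1+Y)$. This is $o(\delta^2)(1+Y)$, because $\sqrt\eps/\delta\le C\eps^{1/6}$. For the first term, the Cauchy--Schwarz inequality and $\delta\le C$ give
\[
\frac1{\eps N^2}\sum\gamma_{ij}\,\omega(g_{ij})\le C\delta^2\sqrt Y\left(\frac1k\sum A_{ij}^2\left(1\wedge NA_{ij}^2\right)\right)^{1/2}.
\]
By Lemma \ref{lemma_deloc}, in which $\vartheta$ is arbitrary, we conclude that
\begin{equation}\label{sum_G}
\left|\E_\Q\,N^{-2}\sum G_{ij}\right|\le o(\delta^2)\,(1+\E_\Q Y)\,.
\end{equation}

\medskip\noindent\fbox{\textbf{Fourth step: Identification of the sum.}}

\smallskip\noindent
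The terms $R_{ij}^2$ contribute at most $N^{-2}\|R\|_2^2\le C\delta^2Y/k$, which is negligible as $k\to\infty$. Let $\underline R=\frac1N\Tr R$. We have
\[
\frac1N\Tr(HR)=1+w\underline R\,,\qquad\frac\delta N\Tr(AR)=\delta^2\int\frac{f'(x)}{x-z}\,d\xi_{s_n}(x)\,.
\]
In case (W), the remaining terms of $N^{-2}\sum G_{ij}$ add up to
\[
1+w\underline R+\underline R^2-\frac{2\delta}N\Tr(AR)=\delta^2s_n(z)^2-D(w)-\frac{2\delta}N\Tr(AR)\,.
\]
By (\ref{q_limit}), this is $\delta^2(\LL_\Phi(s_n,z)+o(1))$.

In case (C), let $S=\mathrm{diag}(I_n,-I_p)$. As $SHS=-H$, the part of $R$ outside the diagonal blocks is $\frac12(R-SRS)=\frac12(R(w)+R(-w))$. By (\ref{blocks}), the remaining terms add up to
\begin{multline*}
1+w\underline R+2\tau_1\tau_2-\frac\delta N\Tr\big(A(R(w)+R(-w))\big)\\
=\frac{\delta^2}2\left(\LL_\Phi(s_n,z)+o(1)\right)-\frac\delta N\Tr(AR(-w))\,.
\end{multline*}
In the last trace, the eigenvalues of $H$ above $-E/2$ contribute $O(kY)$, and each of the others contributes $O(\ell)$. So the last term is $O(\delta\eps Y+\delta\ell)=o(\delta^2)(1+Y)$. In both cases, the proposition follows from (\ref{sum_G}).
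\end{proof}

\section{Large deviations}\label{section_LDP}

We now prove Theorem \ref{thm_LDP}. The only property of the matrices that we use is Theorem \ref{thm_loop}.

\subsection{Subsequential rate functions}

For any tilt, Jensen's inequality and Theorem \ref{thm_loop} give
\begin{equation}\label{laplace}
\limsup_{n\to\infty}\frac1{k^2}\log\E\,e^{k^2\Phi(s_n)}\le\limsup_{n\to\infty}\E_\Q\Phi(s_n)\le C_\Phi\,.
\end{equation}
Taking $\Phi(s)=\pm\Reel s(\ii)$ and $\Phi(s)=\Imag s(\ii)$, we see that $(s_n)$ is exponentially tight in $\NN$ at speed $k^2$. By \cite[Lemma 4.1.23]{DZ}, every subsequence has a further subsequence along which $s_n$ satisfies an LDP with some good rate function $\II$. We fix such a subsequence. The same three tilts show that, for an absolute constant $C$,
\begin{equation}\label{coercive}
|s(\ii)|\le C(1+\II(s))\,.
\end{equation}

\begin{Lemma}\label{lemma_max}
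For every tilt $\Phi$, the function $\Phi-\II$ attains its maximum at some $s$ satisfying (\ref{loop}).
\end{Lemma}

\begin{proof}
By (\ref{laplace}) applied to $2\Phi$, Varadhan's lemma is available \cite[Theorem 4.3.1 and Exercise 4.3.11]{DZ}. For every closed set $F$, it gives
\[
\limsup\frac1{k^2}\log\Q(s_n\in F)\le\sup_F(\Phi-\II)-\sup_\NN(\Phi-\II)\,.
\]
Since $\Phi-\II$ is upper semi-continuous, the limit points of the laws of $s_n$ under $\Q$ are carried by its maximizers. By Theorem \ref{thm_loop}, limit points exist and are carried by solutions of (\ref{loop}).
\end{proof}

\subsection{A change of variables formula}

Let $J$ be a bounded open interval. Let $\phi$ be a smooth increasing diffeomorphism of $\R$, equal to the identity outside a compact subset of $J$. It acts continuously on $\NN$ by
\[
(\phi_*s)(z)=s(z)+\int\left(\frac1{\phi(x)-z}-\frac1{x-z}\right)d\xi_s(x)\,.
\]
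The measure of $\phi_*s$ is the image of $\xi_s$ by $\phi$, and $\langle\phi_*s,f\rangle=\langle s,f\circ\phi\rangle$ for $f\in\TT$. The function
\[
h_s(z)=s(z)-\int_J\frac{d\xi_s(x)}{x-z}
\]
extends analytically across $J$, is real on $J$, and is the same for $s$ and $\phi_*s$. Let $V_s$ be a real primitive of $h_s$ on $J$. It plays the role of the potential created by the eigenvalues outside $J$.

The next proposition says that moving the eigenvalues by $\phi$ costs no more than it would for a Gaussian matrix.

\begin{Proposition}\label{prop_transport}
If $\II(s)<\infty$, then
\begin{multline}\label{transport}
\II(\phi_*s)-\II(s)\\
\le-\frac12\iint_{J^2}\log\phi[x,y]\,d\xi_s(x)\,d\xi_s(y)+\int_J(V_s\circ\phi-V_s)\,d\xi_s\,.
\end{multline}
\end{Proposition}

\begin{proof}
\emph{The loop equation along a vector field.} For $\psi\in C_c^\infty$ supported in $J$ and $u\in\NN$, set
\[
j(u,\psi)=-\frac12\iint_{J^2}\psi[x,y]\,d\xi_u(x)\,d\xi_u(y)+\int\psi h_u\,d\xi_u\,.
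\]
Extend $u$ by $u(\bar z)=\overline{u(z)}$, and let $\nu_\psi$ be the measure in (\ref{HS}). We claim that
\begin{equation}\label{j_formula}
j(u,\psi)=\frac12\int u(z)^2\,d\nu_\psi(z)\,.
\end{equation}
To see this, expand the square of $u=h_u+\int_J\frac{d\xi_u(x)}{x-z}$, and recall that $\nu_\psi$ annihilates the functions analytic on $J+\ii\R$. The integral of $h_u^2$ is 0, that of $\frac{h_u(z)}{x-z}$ is $h_u(x)\psi(x)$, and that of $\frac1{(x-z)(y-z)}$ is $-\psi[x,y]$. This proves (\ref{j_formula}).

It follows that $j$ is continuous in $u$ and that $|j(u,\psi)|\le C|u(\ii)|^2$, where $C$ depends only on $J$ and on the $C^3$ norm of $\psi$. Moreover, if $u$ solves (\ref{loop}), then integrating that equation against $\nu_\psi$ gives
\begin{equation}\label{loop_psi}
\int\psi f'\,d\xi_u=j(u,\psi)\,.
\end{equation}

\emph{Penalization.} For $t\in[0,1]$, let $\phi_t=(1-t)\Id+t\phi$, $\psi_t=(\phi-\Id)\circ\phi_t^{-1}$ and $u_t=(\phi_t)_*s$. By differentiation in $t$, the right-hand side of (\ref{transport}) equals $\int_0^1j(u_t,\psi_t)\,dt$.

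Choose a dense sequence $(z_a)$ in $\HH$ with $z_1=\ii$, and define
\begin{equation}\label{penalty}
\Psi_r(u)=r\sum_{a=1}^r\frac{|u(z_a)-s(z_a)|^2}{1+|u(z_a)-s(z_a)|^2}\,.
\end{equation}
By Vitali's theorem, any sequence $(u^r)$ for which $\Psi_r(u^r)$ is bounded converges to $s$. The function $\Phi_{r,t}(u)=-\Psi_r((\phi_t^{-1})_*u)$ is a tilt. Since $\partial_t(f\circ\phi_t^{-1})=-\psi_t\,(f\circ\phi_t^{-1})'$, we have
\[
\partial_t\Phi_{r,t}(u)=-\int\psi_t\,(\nabla\Phi_{r,t}(u))'\,d\xi_u\,.
\]

Let $m_r(t)=\min_\NN(\II-\Phi_{r,t})$, so that $m_r(0)\le\II(s)$. The minimum can be restricted to the compact set $\{\II\le r^2\}$, hence $m_r$ is Lipschitz. By Lemma \ref{lemma_max}, there is a minimizer $u_{r,t}$ satisfying the loop equation. The function $t'\mapsto\II(u_{r,t})-\Phi_{r,t'}(u_{r,t})$ lies above $m_r$ and touches it at $t'=t$. So, wherever $m_r$ is differentiable, (\ref{loop_psi}) gives
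\begin{equation}\label{envelope}
m_r'(t)=j(u_{r,t},\psi_t)\,.
\end{equation}

\emph{Passage to the limit.} If $m_r(t)\le r/2$, then the term $a=1$ in (\ref{penalty}) shows that the value at $\ii$ of $(\phi_t^{-1})_*u_{r,t}$ is within 1 of $s(\ii)$. In that case $|j(u_{r,t},\psi_t)|\le C_0$, with $C_0$ independent of $r$ and $t$. By continuity, we get $m_r\le\II(s)+C_0$ on all of $[0,1]$ as soon as $r>2(\II(s)+C_0)$.

Consequently $u_{r,t}\to u_t$ for every $t$ as $r\to\infty$. Lower semi-continuity, (\ref{envelope}) and dominated convergence now give
\[
\II(u_1)\le\liminf_{r\to\infty}m_r(1)\le\II(s)+\int_0^1j(u_t,\psi_t)\,dt\,.\qedhere
\]
\end{proof}

\subsection{Equilibrium measures}

Write $I_0$ for the supremum in (\ref{rate}), so that $I(\xi)=I_0(\xi)+\int\zeta\,d\xi$. The function $I$ is non-negative and vanishes at $\xi_0$. It is a supremum of functions of the form $\int f\,d\xi-C$ with $f\in C_c^\infty$, and its level sets have bounded mass on each compact set. Hence it is a good rate function. It is strictly convex where it is finite, because $2I_0(\xi)$ is the squared norm of $\xi-\xi_0$ in the dual of the pre-Hilbert space $(C_c^\infty,\sigma)$.

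The following lemma allows us to recognize minimizers.

\begin{Lemma}\label{lemma_verif}
Let $s\in\NN$ and $\xi=\xi_s$ satisfy $\int_\HH|s-s_0|^2<\infty$ and $\int\zeta\,d\xi<\infty$. Let $g$ be the real part of a primitive of $s-s_0$. Assume that $g$ extends continuously to $\overline\HH$, tends to 0 at infinity, and vanishes on $\supp\xi_0$ outside a compact set. Then $I_0(\xi)=\frac12\int g\,d(\xi-\xi_0)$, and for every $\xi'$ with $I(\xi')<\infty$,
\[
I(\xi')\ge I(\xi)+\int(g+\zeta)\,d(\xi'-\xi)\,.
\]
\end{Lemma}

\begin{proof}
The function $g$ is the Poisson integral of its boundary values. Douglas' formula gives $\sigma^2(g)=\frac1\pi\int_\HH|\nabla g|^2=\frac1\pi\int_\HH|s-s_0|^2<\infty$. Since $\Imag(s-s_0)=-\partial_yg$, Stieltjes inversion and Green's formula give
\begin{equation}\label{green}
\int f\,d(\xi-\xi_0)=\sigma(f,g)\qquad\text{for }f\in C_c^\infty\,.
\end{equation}
In particular $I_0(\xi)\le\frac12\sigma^2(g)$.

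The functions $\mathrm{sign}(g)(|g|-\vartheta)_+$ have compact support. As $\vartheta\to0$, they converge to $g$ uniformly and, by dominated convergence, for the norm $\sigma$. Mollifying them, we obtain functions $f_r\in C_c^\infty$ which converge to $g$ in both senses and vanish on $\supp\xi_0$ outside a fixed compact set. A measure $\xi'$ with $\int\zeta\,d\xi'<\infty$ has finite mass outside $\supp\xi_0$. We may therefore pass to the limit in (\ref{green}) and in the definition of $I_0(\xi')$:
\[
\int g\,d(\xi-\xi_0)=\sigma^2(g)\,,\qquad I_0(\xi')\ge\int g\,d(\xi'-\xi_0)-\frac12\sigma^2(g)\,.
\]
Taking $\xi'=\xi$ shows that $I_0(\xi)=\frac12\sigma^2(g)$, and both claims follow.
\end{proof}

\begin{Proposition}\label{prop_equilibrium}
Let $f\in C_c^\infty$. The function $\xi\mapsto\int f\,d\xi-I(\xi)$ has a unique maximizer $\xi^f$. Moreover, $s\mapsto\langle s,f\rangle-\II(s)$ has a maximizer $s$ such that $\xi_s=\xi^f$.
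\end{Proposition}

\begin{proof}
By Lemma \ref{lemma_max}, some maximizer $s$ of $\langle\cdot,f\rangle-\II$ satisfies (\ref{loop}). Let $\xi=\xi_s$. By strict convexity, it suffices to show that $\xi$ maximizes $\xi'\mapsto\int f\,d\xi'-I(\xi')$.

\emph{Regularity.} For $z$ in a bounded subset of $\HH$, the right-hand side of (\ref{loop}) is $2f'(\Reel z)s(z)+O(1)$. So $s$ is bounded on bounded sets, and $\xi$ has a locally bounded density.

For $L$ large, the right-hand side of (\ref{loop}) is analytic in $\{|z|>L\}$, real on the real axis, and $O(1/|z|)$. On $\HH\cap\{|z|>L\}$, we deduce that
\[
s(z)=s_0(z)\left(1+\frac2{q(z)}\int\frac{f'(x)}{x-z}\,d\xi(x)\right)^{1/2},
\]
the sign being fixed by $\Imag s\ge0$. Hence $\xi$ and $\xi_0$ have the same support outside $[-L,L]$. Moreover,
\begin{equation}\label{infinity}
s(z)-s_0(z)=\ii\alpha/z+O(|z|^{-3/2})
\end{equation}
for some real $\alpha$, with $\alpha=0$ at the edge.

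\emph{Minimality.} Let $J'$ be a compact interval inside a bounded open interval $J$. The maximality of $s$ and Proposition \ref{prop_transport} give, for every $\phi$ as in that proposition,
\begin{equation}\label{orbit}
-\frac12\iint_{J^2}\log\phi[x,y]\,d\xi\,d\xi+\int_J\big((V_s-f)\circ\phi-(V_s-f)\big)\,d\xi\ge0\,.
\end{equation}
Let $\xi'$ be a measure with locally bounded density, which agrees with $\xi$ outside $J'$ and has the same mass on $J'$. It is the image of $\xi$ by a non-decreasing map $T$ equal to the identity outside $J'$.

Apply (\ref{orbit}) to the convolutions of $\vartheta\Id+(1-\vartheta)T$ with an even approximate identity. They satisfy $\phi[x,y]\ge\vartheta$ and converge $\xi$-almost everywhere. By Fatou's lemma, (\ref{orbit}) holds for $\vartheta\Id+(1-\vartheta)T$. Its divided differences are at least $(1-\vartheta)T[x,y]$, so letting $\vartheta\to0$ gives (\ref{orbit}) for $T$. In other words, among all such $\xi'$, the measure $\xi$ minimizes
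\[
-\frac12\iint_{J^2}\log|x-y|\,d\xi'\,d\xi'+\int_J(V_s-f)\,d\xi'\,.
\]
Note that this comparison allows mass to cross the gaps in the support of $\xi$.

\emph{Identification.} Let $U$ be the real part of a primitive of $s$. It is continuous on $\overline\HH$, and on $J$ it equals $V_s(x)-\int_J\log|x-y|\,d\xi(y)$ up to a constant. Differentiating along the segment from $\xi$ to $\xi'$ gives $\int(U-f)\,d(\xi'-\xi)\ge0$. As $J'$ and $\xi'$ are arbitrary, $U-f$ attains its minimum over $\R$ at every point of $\supp\xi$. We normalize $U$ so that this minimum is 0.

Set $g(z)=U(z)-\Reel\int_0^zs_0$. On $\R$ we have $g=U-\zeta$, so
\begin{equation}\label{frostman}
g+\zeta\ge f\quad\text{on }\R\,,\qquad g+\zeta=f\quad\text{on }\supp\xi\,.
\end{equation}
In particular, $g$ vanishes on $\supp\xi_0$ outside a compact set. By (\ref{infinity}), $g(z)=\alpha'-\alpha\arg z+O(|z|^{-1/2})$ for some constant $\alpha'$. In the bulk, $g$ vanishes near both ends of $\R$. At the edge, it vanishes near $-\infty$ and $\alpha=0$. So $\alpha=\alpha'=0$ in both cases, and Lemma \ref{lemma_verif} applies. Together with (\ref{frostman}), it gives $I(\xi')\ge I(\xi)+\int f\,d(\xi'-\xi)$ for all $\xi'$.
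\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm_LDP}]
By the contraction principle \cite[Theorem 4.2.1]{DZ}, along our subsequence $\xi_{s_n}$ satisfies the LDP with good rate function $\bar\II(\xi)=\inf\{\II(s):\xi_s=\xi\}$. We show that $\bar\II=I$.

Fix $f\in C_c^\infty$. The two finite convex functions
\[
\theta\mapsto\sup_\xi\left(\theta\int f\,d\xi-\bar\II(\xi)\right),\qquad\theta\mapsto\sup_\xi\left(\theta\int f\,d\xi-I(\xi)\right)
\]
vanish at 0. By Proposition \ref{prop_equilibrium}, they have the common subgradient $\int f\,d\xi^{\theta f}$ at each $\theta$. They are therefore equal. This has two consequences. Every minorant of $I$ of the form $\int f\,d\xi-C$ is also a minorant of $\bar\II$, so $\bar\II\ge I$. And since both suprema are attained at $\xi^f$ when $\theta=1$, we have $\bar\II(\xi^f)=I(\xi^f)$.

Now let $I(\xi)<\infty$. Take a sequence $(f_a)$ in $C_c^\infty$ which determines vague convergence, and let $\xi^{(r)}$ be a minimizer of
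\[
\xi'\mapsto I(\xi')+r\sum_{a=1}^r\left(\int f_a\,d(\xi'-\xi)\right)^2.
\]
Then $I(\xi^{(r)})\le I(\xi)$ and $\xi^{(r)}\to\xi$. By convexity of $I$, we have $\xi^{(r)}=\xi^f$ for $f=-2r\sum_{a\le r}\left(\int f_a\,d(\xi^{(r)}-\xi)\right)f_a$. Lower semi-continuity gives $\bar\II(\xi)\le\liminf_rI(\xi^{(r)})\le I(\xi)$.

The rate function does not depend on the subsequence, so the whole sequence $\xi_{s_n}$ satisfies the LDP with rate function $I$. This settles case (W).

In case (C), the local coordinate $x$ of an eigenvalue of $H$ near $E$ corresponds to the local coordinate $x+\ell x^2/(2E)$ of an eigenvalue of $M$. So, for $f\in C_c^\infty$, we have $|\int f\,d(\xi_n-\xi_{s_n})|\le C\ell\,\xi_{s_n}([-C,C])$. By exponential tightness, $\xi_n$ and $\xi_{s_n}$ are exponentially equivalent, and they satisfy the same LDP \cite[Theorem 4.2.13]{DZ}.
\end{proof}

\section{Gap probabilities}\label{section_gap}

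It remains to prove Theorem \ref{thm_gap}.

\subsection{Upper bounds}

In the bulk, let $a>0$ and $s(z)=\ii\pi z/\sqrt{z^2-a^2}$. Its measure $\xi_a^*$ has density $|x|/\sqrt{x^2-a^2}$ on $\{|x|>a\}$. Lemma \ref{lemma_verif} applies with $g(x)=-\pi\sqrt{(a^2-x^2)_+}$. As $g$ vanishes outside $(-a,a)$, the measure $\xi_a^*$ minimizes $I$ on the closed set $\{\xi:\xi((-a,a))=0\}$, and
\[
I(\xi_a^*)=-\frac12\int g\,dx=\frac{\pi^2a^2}4\,.
\]
With $a=1/2$, Theorem \ref{thm_LDP} gives the upper bound in (i).

At the edge, let $s(z)=\sqrt{z+1}-\frac1{2\sqrt{z+1}}$, whose measure is supported in $(-\infty,-1]$. Lemma \ref{lemma_verif} applies with
\[
(g+\zeta)(x)=\tfrac23(x+1)_+^{3/2}-(x+1)_+^{1/2}\,.
\]
The minimum of $I$ on the closed set $\{\xi:\xi((-1,\infty))=0\}$ is therefore
\[
-\frac12\int g\,d\xi_0=\frac1{2\pi}\int_0^1\left(t^{1/2}-\tfrac23t^{3/2}\right)\sqrt{1-t}\,dt=\frac1{24}\,.
\]
This proves (ii).

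\subsection{Lower bound in the bulk}

The LDP produces an interval containing $o(k)$ eigenvalues, and these must still be removed. We first nearly empty the interval for a minor of $H$, and then use the remaining rows to expel the last eigenvalues.

\begin{proof}[Proof of the lower bound in (i)]
Fix $\frac12<a''<a'<a<\frac34$ and a small $\vartheta>0$, and let $m=\lfloor\vartheta k\rfloor$. In this proof, the constants $C$ do not depend on $\vartheta$. Write
\[
H=\begin{pmatrix}H'&Z/\sqrt N\\Z^t/\sqrt N&H''\end{pmatrix},
\]
where $H''$ is $m\times m$. Up to a scalar factor tending to 1, $H'$ is a matrix of the same model, observed in a bulk window. All previous results thus apply to it.

\medskip\noindent\fbox{\textbf{First step: A good event for the minor.}}

\smallskip\noindent
Let $R'=(H'-E-\ii\ell)^{-1}$. We claim that there is an event $\mathcal A$, depending only on $H'$, with $\PR(\mathcal A)\ge\exp(-k^2(\pi^2a^2/4+o(1)))$, on which:
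\begin{itemize}
\item $H'$ has at most $m$ eigenvalues within $a'\ell$ of $E$, and at least $m$ within $\ell$ of $E$;
\item $|\Tr R'|\le CN$ and $\max_{i,j}|R'_{ij}|\le K\Gamma$, where $K$ may depend on $\vartheta$.
\end{itemize}
For our purpose it is enough to find $\mathcal A$ along a subsequence as in Section \ref{section_LDP}. Choose $s$ with $\xi_s=\xi_a^*$ and $\II(s)=\pi^2a^2/4$. By (\ref{coercive}), $|s(\ii)|\le C$. So all the listed properties, except the bound on the entries, hold when the local Stieltjes transform of $H'$ lies in a small neighbourhood of $s$.

Consider the tilt $-\Psi_r$ of (\ref{penalty}), centred at $s$. For $r$ large, the maximizers of $-\Psi_r-\II$ lie in this neighbourhood. The proof of Lemma \ref{lemma_max} and Lemma \ref{lemma_resolvent} then show that the listed properties hold with $\Q$-probability tending to 1. Finally, since $\Psi_r\ge0$ and $\Psi_r(s)=0$,
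\[
\PR(\mathcal A)\ge\Q(\mathcal A)\,\E\,e^{-k^2\Psi_r}\ge e^{-k^2(\II(s)+o(1))}\,.
\]

We now condition on $H'$ and assume that $\mathcal A$ holds. Let the columns of $U$ be orthonormal eigenvectors of $H'$ for the $m$ eigenvalues closest to $E$. For $|x-E|\le a''\ell$, let $R_1(x)$ be the inverse of $H'-x$ on the orthogonal complement of these vectors, extended by 0. In an eigenbasis of $H'$, the diagonal matrix $R_1(x)-R'$ is bounded in modulus by $C\Imag R'$. Together with (\ref{blocks}), this gives
\begin{equation}\label{R1}
\|R_1\|\le\frac{CN}k\,,\quad\|R_1\|_2^2\le\frac{CN^2}k\,,\quad|(R_1)_{jj}|\le CK\Gamma\,,\quad\Big|\sum_{j\in B}(R_1)_{jj}\Big|\le CN\,.
\end{equation}
Here $B$ indexes the random rows of $Z$: all rows in case (W), the first $n$ in case (C).

\medskip\noindent\fbox{\textbf{Second step: Shifting the last columns.}}

\smallskip\noindent
Let $\widetilde U=U$ in case (W). In case (C), let $\widetilde U=U+SU$ with $S=\mathrm{diag}(I_n,-I_{p-m})$; the columns of $SU$ are eigenvectors with eigenvalues near $-E$. In both cases, the rows of $\widetilde U$ vanish outside $B$, $U^t\widetilde U=I_m$, and $\|R_1\widetilde U\|\le C$. Since $UU^t\le2\ell\Imag R'$, these rows have squared norm at most $CK\Gamma\ell$.

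Let $L$ be a large constant, $O$ an $m\times m$ orthogonal matrix, and $P=L\sqrt k\,\widetilde UO$. Choosing $O$ from the Haar measure and using a union bound, we see that $O$ can be selected so that
\[
\mu:=\max_{i,j}|P_{ij}|\le CL\sqrt{K\Gamma\ell\log N/\vartheta}\,.
\]
The assumption $k\le n/\log^2n$ ensures that $\Gamma\mu\to0$.

Let $\widetilde\PR$ be the product law obtained by exponentially tilting each random entry $Z_{ij}$ so that its mean becomes $P_{ij}$. Its relative entropy is at most $C\|P\|_2^2\le CL^2\vartheta k^2$. Under $\widetilde\PR$, the random entries of $W=Z-P$ are independent, centred and uniformly sub-Gaussian, with variances $1+O(\mu)$. With $\widetilde\PR$-probability tending to 1, we have
\[
\|U^tW\|\le C\sqrt m\,,\quad\|W\|\le C\sqrt N\,,\quad\|H''\|\le1\,,\quad\sup_x\|W^tR_1(x)W\|\le CN\,.
\]
The first three bounds are the usual net estimates. For the last one, $R_1(x)$ is non-decreasing in $x$, so it suffices to consider the two endpoints. For a fixed unit vector $y$, the vector $Wy$ has independent coordinates. By (\ref{R1}), the mean of $y^tW^tR_1Wy$ is $O(N)$, and by (\ref{HW}) a deviation larger than $tN$ has probability at most $4e^{-tk/C}$ for $t\ge1$. A net of $9^m$ unit vectors completes the argument.

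On this event, for $n$ large, $\|Z^tR_1(x)Z\|\le CN$ with $C$ independent of $L$. Moreover, the smallest singular value $\varsigma$ of the square matrix $U^tZ/\sqrt N$ satisfies $\varsigma\ge(L-C)\sqrt\eps$.

\medskip\noindent\fbox{\textbf{Third step: Absence of eigenvalues.}}

\smallskip\noindent
Let $|x-E|\le a''\ell$, and suppose that $(U\alpha+v,\beta)$ is in the kernel of $H-x$, with $U^tv=0$. Then $v=-R_1(x)Z\beta/\sqrt N$, and
\[
\frac{U^tZ}{\sqrt N}\beta=(x-U^tH'U)\alpha\,,\qquad\frac{Z^tU}{\sqrt N}\alpha=\left(x-H''+\frac{Z^tR_1(x)Z}N\right)\beta\,.
\]
Hence $\varsigma|\beta|\le2\ell|\alpha|$ and $\varsigma|\alpha|\le C|\beta|$. As $\ell\le C\eps$ in the bulk, a large enough $L$, independent of $\vartheta$, forces $\alpha=\beta=0$ and so $v=0$.

Thus the event that $H$ has no eigenvalue within $a''\ell$ of $E$ has $\widetilde\PR$-probability at least $1/2$. By the entropy inequality, its $\PR$-probability given $H'$ is at least $\frac14e^{-C\vartheta k^2}$. For $n$ large, it implies the event of the theorem. The lower limit in (i) is therefore at least $-\pi^2a^2/4-C\vartheta$. We let $\vartheta\to0$ and then $a\to1/2$.
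\end{proof}

\appendix

\section{Concentration bounds}\label{appendix_concentration}

\subsection{Two classical inequalities}

\begin{Proposition}[Hanson--Wright inequality, see \cite{RV}]
Let $Z$ be a vector with independent, centred, uniformly sub-Gaussian coordinates. For every complex matrix $A$ and $t>0$,
\begin{equation}\label{HW}
\PR\left(|Z^tAZ-\E Z^tAZ|>t\right)\le4\exp\left(-\frac1C\left(\frac{t^2}{\|A\|_2^2}\wedge\frac t{\|A\|}\right)\right),
\end{equation}
where $C$ depends only on the sub-Gaussian bound.
\end{Proposition}

\begin{Proposition}[see {\cite[Theorem 6.7]{BLM}}]\label{prop_BLM}
Let $F$ be a function of finitely many independent variables, and let $F_e$ be its infimum over the variable with index $e$. If $\sum_e(F-F_e)^2\le v$ everywhere, then $\PR(F>\E F+t)\le e^{-t^2/(2v)}$ for $t>0$.
\end{Proposition}

\subsection{Spectral mass of a fixed subspace}

The following estimate, stated with the notations of Section \ref{section_loop}, was used in Lemma \ref{lemma_deloc}. What matters is that its exponent is much larger than $k^2$.

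\begin{Proposition}\label{prop_subspace}
For every $\vartheta>0$ there is $C$ such that, for $n$ large and every deterministic orthogonal projection $\Pi$ of rank at most $k$,
\[
\PR\left(\Tr(\Pi\chi)>\vartheta k\right)\le\exp\left(-\frac{kN}{C\Gamma^4}\right).
\]
\end{Proposition}

\begin{proof}
Fix a small dyadic $\eta$ and let $R=R(E+\ii\eta)$. For $n$ large we have $\ell\le\eta$, hence $\chi\le\eta\Imag R$. It suffices to bound $F(H)=\eta\Tr(\Pi\Imag R)$.

\emph{Mean.} The matrix $T=\eta\,\E\Imag R$ satisfies $0\le T\le I_N$ and is invariant under permutations of the indices within each block. It is therefore the sum of a diagonal matrix with entries in $[0,2\max_iT_{ii}]$ and a matrix of rank at most 2 and norm at most 3. Lemma \ref{lemma_resolvent} for $\Phi=0$ gives $T_{ii}\le K\eta+N^{-20}$. As $k\to\infty$, we can choose $\eta$ so that $\E F(H)\le\vartheta k/4$ for $n$ large. The constants below depend on $\eta$ and $\vartheta$.

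\emph{Truncation.} Let $\widetilde H$ be obtained by replacing by 0 the entries of $X$ whose modulus exceeds $\Gamma$. Let $\Sigma$ be the sum of the squares of the independent entries so removed. For a small constant $a>0$,
\[
\E\,e^{a\Sigma}\le\left(1+Ce^{-a\Gamma^2}\right)^{N^2}\le e^{\eps^2N^2}=e^{k^2}\,.
\]
Moreover $|F(H)-F(\widetilde H)|\le C\sqrt k\,\|H-\widetilde H\|_2\le C\sqrt{k\Sigma/N}$. So this difference has mean $O(k\sqrt\eps)$, and it exceeds $\vartheta k/4$ with probability at most $e^{-kN/C}$.

\emph{Concentration.} Let $R$ now be the resolvent of $\widetilde H$. Changing the truncated entry $(i,j)$ adds a matrix $\Delta$ supported in $\{i,j\}^2$, with $\|\Delta\|\le2\Gamma/\sqrt N$. The new resolvent is $R'=R-R\Delta R+R\Delta R'\Delta R$. With $u_i=|\Pi Re_i|^2$, the change in $F$ is thus at most
\[
\frac{C\Gamma}{\sqrt N}|(R\Pi R)_{ij}|+\frac{C\Gamma^2}N(u_i+u_j)\,.
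\]
We have $\|R\Pi R\|_2^2\le Ck$, $u_i\le C$ and $\sum_iu_i\le Ck$. Hence the sum of the squares of these bounds is at most $C\Gamma^4k/N$. Proposition \ref{prop_BLM} gives
\[
\PR\left(F(\widetilde H)>\E F(\widetilde H)+\vartheta k/4\right)\le\exp(-kN/(C\Gamma^4))\,.
\]
The three estimates together prove the proposition.
\end{proof}

\section{Technical tools}\label{appendix_tools}

\subsection{Stieltjes transforms}\label{nevanlinna}

Every $s\in\NN$ has a Nevanlinna representation
\[
s(z)=\alpha+\beta z+\int\left(\frac1{x-z}-\frac x{1+x^2}\right)d\xi_s(x)\,,
\]
with $\alpha=\Reel s(\ii)$, $\beta\ge0$ and $\beta+\int(1+x^2)^{-1}d\xi_s=\Imag s(\ii)$. It follows that $|s(z)|\le C|s(\ii)|/\Imag z$ on bounded sets. By Montel's theorem, the sets $\{|s(\ii)|\le L\}$ are compact in the Polish space $\NN$. The map $s\mapsto\int F\,d\xi_s$ is continuous whenever $F$ is continuous and $F(x)=o(x^{-2})$ at infinity.

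We also use the Helffer--Sj\"ostrand formula. For $\psi\in C_c^\infty$, let
\[
\widetilde\psi(x+\ii y)=\left(\psi(x)+\ii y\psi'(x)-\tfrac12y^2\psi''(x)\right)\varrho(y)\,,
\]
where $\varrho\in C_c^\infty$ equals 1 near 0. Let $\nu_\psi$ be the measure on the plane with density $\frac1\pi\bar\partial\widetilde\psi$, which is $O(y^2)$. Then $\nu_\psi$ has compact support, and
\begin{equation}\label{HS}
\psi(x)=\int\frac{d\nu_\psi(z)}{x-z}\,,\qquad\int\frac{d|\nu_\psi|(z)}{|\Imag z|^2}<\infty\,.
\end{equation}
If $\psi$ is supported in an open interval $J$, an integration by parts shows that $\nu_\psi$ annihilates every function analytic on $J+\ii\R$. A representation (\ref{HS}) with compact support also exists for the derivative of any $f\in\TT$: for $(x-z_0)^{-2}$, use Cauchy's formula on a small circle around $z_0$.

\subsection{Moments of a tilted variable}

\begin{Lemma}\label{lemma_tilt}
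Let $Z$ be centred and sub-Gaussian, with variance $b$. There are $\tau_0,C>0$ with the following property. Suppose that $|v(x)-v(0)-gx|\le\tau x^2$ for all $x$, where $g\in\R$ and $0\le\tau\le\tau_0$. Let $\E^v$ be the expectation for the law of $Z$ tilted by $e^v$. Then
\[
|\E^vZ-bg|\le C(\tau+|g|\wedge g^2)\,,\qquad|\E^vZ^2-b|\le C(\tau+|g|+g^2)\,.
\]
\end{Lemma}

\begin{proof}
We may assume $v(0)=0$. Choose $a>0$ with $\E e^{4aZ^2}\le2$, and let $\tau_0=a$. Then $|v(x)|\le g^2/(4a)+2ax^2$, and $\E e^{v(Z)}\ge e^{-ab}$ by Jensen's inequality. Hence $\E^ve^{aZ^2}\le Ce^{g^2/(4a)}$, and Jensen's inequality again gives $\E^vZ^2\le C(1+g^2)$. This proves both bounds when $|g|\ge1$.

When $|g|\le1$, we have $|e^{v(x)}-1-gx|\le C(\tau+g^2)e^{3ax^2}$. Integrating this against $1$, $x$ and $x^2$ gives the result.
\end{proof}

\end{document}
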